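\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\renewcommand{\P}{{\mathbf P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\newcommand{\su}{{\mathsf u}}
\newcommand{\st}{{\mathsf t}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tw}{Tw}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{thm}{Theorem}

\title{The Deligne--Simpson problem for linear $q$-difference equations on the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

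\begin{document}
\maketitle

\begin{abstract}
For every $q$ that is not a root of unity, we determine which local data belong to an irreducible linear $q$-difference equation with rational coefficients.
\end{abstract}

\section{Introduction}

Let $q\in\C^*$ not be a root of unity. We prove the following result on equations $a(x)f(qx)=f(x)$ with $a\in GL_n(\C(x))$.

\begin{thm}\label{thm:main}
Prescribe formal types at $0$ and $\infty$, and elementary divisors along finitely many $q$-orbits in $\C^*$, subject to the rank and degree conditions. Let $\beta$ be the associated vector in the root lattice of the Kac--Moody algebra $E_N$, let $\xi$ be the associated character, and put $g(\gamma)=1+\gamma^2/2$. An irreducible equation with these data exists if and only if
\begin{itemize}
\item $\beta$ is a positive root with $\xi^\beta\in q^{\Z}$, and
\item $g(\beta)>\sum_i g(\gamma^{(i)})$ whenever $\beta$ is a sum of two or more positive roots $\gamma^{(i)}$ with $\xi^{\gamma^{(i)}}\in q^{\Z}$.
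\end{itemize}
\end{thm}

All the terms are defined in Section \ref{sec:torus}. The slopes, the Jordan blocks and the multiplicative relations among the parameters are arbitrary, and $|q|=1$ is allowed.

The construction of $q$-difference equations with given local behaviour goes back to Birkhoff \cite{Bir}. Asking for an irreducible equation gives the $q$-analogue of the Deligne--Simpson problem \cite{Sim}. For Fuchsian differential equations the answer has the shape above, with the roots of a star-shaped quiver. The additive version is due to Crawley-Boevey \cite{CB}. In the multiplicative version sufficiency was proved in \cite{CBS} and necessity in \cite{CBH}, \cite{Shu}; see also \cite{Hen}. For Fuchsian $q$-difference equations, Sakai and Yamaguchi \cite{SY} introduced spectral types and a middle convolution.

The closest earlier work is that of Rains. In \cite{R1} he replaces an equation by its commutative relaxation, which is a sheaf on a rational surface, and uses the Weyl group to decide whether an integral spectral curve exists. In \cite{R2}, \cite{R3} he realises the equations themselves as sheaves on noncommutative surfaces, which become orders over commutative surfaces at roots of unity. We know of no earlier criterion for the equations themselves that covers all values of the parameters.

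Our method comes from Szab\'o's paper \cite{Sz}. There a Higgs bundle is replaced by its spectral sheaf on a Poisson surface. The Fourier transform leaves this sheaf unchanged, and the symplectic form of the moduli space becomes the Mukai pairing. We use Fourier transforms to move all singularities to $0$ and $\infty$. An equation has no spectral sheaf over $\C$, but it acquires one modulo a prime, where $q$ has finite order; this is modelled on the treatment of connections in \cite{BB}, \cite{Gro}. The relations among the parameters then turn into a non-generic stability condition. We decide when stable sheaves exist by an induction patterned on Crawley-Boevey's. The hardest part is non-existence, and it is supplied by the Mukai pairing, which forces the support of a stable sheaf to move.

Section \ref{sec:torus} defines the local data and the roots. Section \ref{sec:flag} replaces irreducibility by a stability condition that can be reduced modulo primes. Section \ref{sec:sheaves} solves the existence problem for stable sheaves. Section \ref{sec:spectral} constructs the spectral correspondence and proves Theorem \ref{thm:main}.

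\section{Modules over the quantum torus}\label{sec:torus}

Let $A$ be generated over $\C$ by $x^{\pm1},y^{\pm1}$ with $yx=qxy$. A \emph{monomial} is an element $q^ix^ay^b$. A \emph{ray} is a primitive vector $v=(r,d)\in\Z^2$; it defines the valuation $v(x^ay^b)=ra+db$. Choose a monomial $t_v$ of valuation $1$ and put
$$
u_v=-q^{\kappa_v}x^{-d}y^r,\qquad\text{so that}\qquad u_vt_v=q\,t_vu_v .
$$
The integers $\kappa_v$ will be fixed in Lemma \ref{lem:Fuchs}. We often drop the index $v$. For an $A$-module $M$ set $M_v=\C[u^{\pm1}]((t))\otimes_AM$; compare \cite{Sab}.

A simple module $M$ is a quotient of $A/AP$ for some $P\neq0$. Unless $v$ is an inner normal to an edge of the Newton polygon of $P$, the element $P$ becomes invertible in $\C[u^{\pm1}]((t))$, and $M_v=0$. In all cases Weierstrass division shows that $M_v$ is finite-dimensional over $\C((t))$ and has a $\C[[t]]$-lattice stable under $u^{\pm1}$.

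Fix representatives for $\C^*/q^{\Z}$. By the classification of regular singular modules \cite[Ch.~12]{vdPS}, there is a stable lattice $G$ such that the eigenvalues of $u$ on $G/tG$ are among these representatives. The conjugacy class $T_v$ of $u$ on $G/tG$ is independent of $G$ and determines $M_v$. We call $(T_v)_v$ the \emph{local type} of $M$. Its eigenvalues matter only modulo $q^{\Z}$. The Fourier transforms $x\mapsto x^ay^b$, $y\mapsto x^cy^e$ with $ae-bc=1$ merely relabel the rays.

An equation defines the module $V=\C(x)^n$, with $yf=a(x)f(qx)$. It is irreducible if $V$ has no proper nonzero $y$-stable $\C(x)$-subspace. The spaces $V\otimes\C((x))$ and $V\otimes\C((x^{-1}))$ split according to slopes \cite{vdPR}. Their summands are indexed by rays with $r>0$ and $r<0$ respectively, and the summand of $v$ has a lattice stable under $u_v^{\pm1}$. These summands are the \emph{formal types} at $0$ and $\infty$.

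For a $\C[x^{\pm1}]$-lattice $L\subset V$ and $z\in\C^*$, the stalk $(y^iL)_z$ is independent of $i$ and $L$ for $i\ll0$, and also for $i\gg0$. Call these two stalks $L_z^-$ and $L_z^+$. After modifying $L$ at finitely many points, every sequence $(y^iL)_z$ jumps at most once. In a basis of such an $L$, the matrix $a$ is regular and invertible on $\C^*$ except at one point $z$ in each of finitely many $q$-orbits. The exponents $k_1,\dots,k_n$ of its Smith form at $z$ give the relative position of $L_z^-$ and $L_z^+$. They are the \emph{elementary divisors} along the orbit.

\begin{prop}\label{prop:dictionary}
An irreducible $V$ has a smallest nonzero $A$-submodule $M$, and every simple module without $\C[x]$-torsion arises in this way. For $r\neq0$, $M_v$ is the corresponding slope summand of $V$. The class $T_{(0,1)}$ has a Jordan block of size $k_i$ and eigenvalue $-1/z$ for each $k_i>0$. The class $T_{(0,-1)}$ has a block of size $-k_i$ and eigenvalue $-z$ for each $k_i<0$.
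\end{prop}

\begin{proof}
The module $M=\sum_iy^iL$ has stalks $L_z^-+L_z^+$. Every nonzero submodule of $V$ contains a lattice, hence contains $M$. Conversely, a simple torsion-free module has finite rank because of the relation $P$, and its localisation is irreducible.

Let $r\ne0$. The slope summand $V_v$ is a module over $\C[u^{\pm1}]((t))$, which gives a surjection $M_v\to V_v$. Also $M_v$ is a vector space over $\C((x))$ or $\C((x^{-1}))$ of the same pure slope, which gives a surjection $V_v\to M_v$. So both maps are isomorphisms.

Finally, the completion of $G=\sum_{i\geq0}y^iL$ is a stable lattice in $M_{(0,1)}$, and $G/yG=\bigoplus_z(L_z^-+L_z^+)/L_z^+$, summed over the singular points. The ray $(0,-1)$ is treated in the same way.
\end{proof}

A simple module with $\C[x]$-torsion is a quotient of some $A/A(x-z)$, so it has $M_v=0$ for $r\neq0$. It therefore suffices to determine the local types of simple $A$-modules.

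Fix a nonzero local type. Let $J_v$ be the set of pairs $j=(\xi_j,k)$, where $\xi_j$ is an eigenvalue of $T_v$ and $k\geq1$ is at most the size of its largest Jordan block. Let $\beta_j$ be the number of its blocks of size at least $k$. Put $J=\coprod_vJ_v$ and
$$
\Lambda=\Big\{\gamma\in\Z^J:\ \sum_v\sum_{j\in J_v}\gamma_jv=0\Big\},\qquad \xi^\gamma=\prod_j\xi_j^{\gamma_j}.
$$
The \emph{rank and degree conditions} are the two equations expressing $\beta\in\Lambda$.

Blow up torus-fixed points of $\P^2$ to obtain a toric surface $Z$ whose fan contains every ray with $J_v\neq\emptyset$. Let $Z_v$ be its boundary curves. Form the orthogonal sum $\Pi=\Pic Z\oplus\bigoplus_j\Z e_j$ with $e_j^2=-1$, and put
$$
K=K_Z+\sum_je_j,\qquad D_v=Z_v-\sum_{j\in J_v}e_j .
$$
The map $\gamma\mapsto(\gamma\cdot e_j)_j$ identifies the orthogonal complement of the $D_v$ with $\Lambda$. This defines $g(\gamma)=1+\gamma^2/2$ on $\Lambda$.

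The lattice $\Pi$ has an orthogonal basis $h,\epsilon_1,\dots,\epsilon_N$, consisting of the class of a line, the total transforms of the toric exceptional curves, and the $e_j$. We may assume $N\geq4$. Let $W$ be generated by the reflections $s_\gamma(\eta)=\eta+(\eta\cdot\gamma)\gamma$ in the simple roots
$$
h-\epsilon_1-\epsilon_2-\epsilon_3,\qquad \epsilon_i-\epsilon_{i+1}.
$$
Call $\mu_0h-\sum\mu_i\epsilon_i$ \emph{standard} if $\mu_1\geq\dots\geq\mu_N\geq0$ and $\mu_0\geq\mu_1+\mu_2+\mu_3$. The \emph{real roots} are the $W$-translates of the simple roots. The \emph{imaginary roots} are, up to sign, the $W$-translates of the nonzero standard classes orthogonal to $K$. These are the roots of $E_N$ \cite[Ch.~5]{Kac}.

We only use roots lying in $\Lambda$. Such a root is called \emph{positive} if $\sum_j\gamma_j>0$, or if it equals $e_j-e_{j'}$ where $j=(\xi_j,k)$ and $j'=(\xi_j,k')$ lie in the same $J_v$ and $k<k'$. Let $\Delta_\xi$ be the set of positive roots with $\xi^\gamma\in q^{\Z}$. Let $\Sigma_\xi$ be the set of $\gamma\in\Delta_\xi$ such that $g(\gamma)>\sum g(\gamma^{(i)})$ for every decomposition of $\gamma$ into two or more elements of $\Delta_\xi$.

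\section{Flagged modules and their reduction modulo primes}\label{sec:flag}

Let $k$ be an algebraically closed field, let $q\in k^*$ be arbitrary for the moment, and define $A$ over $k$. Fix finitely many rays, all with $r\neq0$. For each of them fix an ordered set $J_v=\{1,\dots,w\}$, elements $\xi_j\in k^*$, and real weights $0\leq\alpha_1\leq\dots\leq\alpha_w<1$.

A \emph{flagged module} is an $A$-module $M$, free of finite rank over $k[x^{\pm1}]$, with
\begin{itemize}
\item decompositions of $A$-modules
$$M\otimes k((x))=\bigoplus_{r>0}M_v,\qquad M\otimes k((x^{-1}))=\bigoplus_{r<0}M_v;$$
\item in each $M_v$, lattices over $k[[x]]$ or $k[[x^{-1}]]$ respectively, stable under $u^{\pm1}$, with
$$
G_0\supset G_1\supset\dots\supset G_w=tG_0,\qquad (u-\xi_j)G_{j-1}\subset G_j .
$$
\end{itemize}
Its \emph{class} is the vector $\gamma_j=\dim G_{j-1}/G_j$. The lattices $G_0$ extend $M$ to a vector bundle $\E$ on $\P^1$, and we set
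$$
\deg M=\chi(\E)+\alpha\cdot\gamma,\qquad \alpha\cdot\gamma=\sum_{j\in J}\alpha_j\gamma_j .
$$
A flagged submodule is a submodule with flags contained in those of $M$. Since $y^iG_0=t^{id}G_0$, the operator $y$ grows at different rates on the different $M_v$. So every submodule respects the decompositions. A saturated submodule and its quotient inherit flags, and the degree is additive.

Throughout the paper, an object is \emph{stable} if it is nonzero, has degree $0$, and all its proper nonzero subobjects have negative degree.

Define a filtration $G^a$, $a\in\R$, by $G^{a+1}=tG^a$ and by $G^a=G_j$ for $\alpha_j<a\leq\alpha_{j+1}$, where $\alpha_0=0$ and $\alpha_{w+1}=1$. For a flagged submodule $\tilde M$ of full rank, summation by parts gives
\begin{equation}\label{eq:colength}
\deg M-\deg\tilde M=\dim M/\tilde M+\sum_v\int_0^1\dim G^a/\tilde G^a\,da .
\end{equation}
Call the flags \emph{minimal} if, for every maximal block $\alpha_{a+1}=\dots=\alpha_b$ of equal weights,
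$$
G_j=(u-\xi_j)\cdots(u-\xi_{a+1})G_a+G_b\qquad(a<j\leq b).
$$

\begin{lem}\label{lem:stable}
A nonzero flagged module of degree $0$ is stable if and only if its flags are minimal and its proper nonzero saturated submodules, with the induced flags, have negative degree.
\end{lem}

\begin{proof}
By (\ref{eq:colength}), saturating a flagged submodule does not lower its degree. A flagged submodule of full rank has degree $0$ exactly when it has the same underlying module and the same lattices at the ends of the blocks. The displayed formula defines the smallest such submodule.
\end{proof}

\begin{lem}\label{lem:Fuchs}
The integers $\kappa_v$ can be chosen, independently of $k,q,\xi$, so that every flagged module of class $\gamma$ satisfies
\begin{equation}\label{eq:Fuchs}
\gamma\in\Lambda,\qquad q^{\chi(\E)}\xi^\gamma=1 .
\end{equation}
\end{lem}

\begin{proof}
Start with $\kappa_v=0$. The rank is $n=\sum_{r>0}r\gamma_j=-\sum_{r<0}r\gamma_j$. Let $\omega$ generate $\det M$, so that $y\omega=cx^\nu\omega$. Let $x^a\omega$ and $x^b\omega$ generate $\det\E$ at $0$ and $\infty$. Then $\chi(\E)=b-a+n$. The operator $y$ multiplies the first frame by $q^acx^\nu$, and $y^{-1}$ multiplies the second by $q^{\nu-b}c^{-1}x^{-\nu}$.

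The first factor can be computed on the graded spaces $\bigoplus_it^iG_0/t^{i+1}G_0$, and it is multiplicative along the flags. It is therefore a product of contributions, one for each basis $e,te,\dots,t^{r-1}e$ with $ue=\xi_je$. Write $x$ and $y$ as monomials in $t$ and $-u$. Then $y$ permutes this basis cyclically up to scalars and powers of $x$, with determinant $(-1)^rq^{\kappa'_v}\xi_jx^d$ for an integer $\kappa'_v$ independent of $\xi_j$. The same computation for $x^{-1},y^{-1}$ applies at $\infty$.

Comparing exponents gives $\nu=\sum_{r>0}d\gamma_j=-\sum_{r<0}d\gamma_j$, so $\gamma\in\Lambda$. Multiplying the coefficients gives $q^{\nu+a-b}=\prod(q^{\kappa'_v}\xi_j)^{\gamma_j}$. As $\nu$ and $n$ are integral linear forms in the sums $\sum_{j\in J_v}\gamma_j$, the extra powers of $q$ can be absorbed in the $\kappa_v$.
\end{proof}

Return to $k=\C$, $q$ of infinite order, and a local type all of whose rays have $r\neq0$. Let $\Gamma\subset\C^*$ be generated by $q$ and the $\xi_j$. Choose a homomorphism $\lambda:\Gamma\to\R$ with $\lambda(q)=1$ whose kernel is the torsion subgroup. Choose the representatives so that
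$$
\alpha_j=\lambda(\xi_j)\in[0,1).
$$
Order $J_v$ by increasing weight, listing the pairs with a given eigenvalue by increasing second entry.

\begin{prop}\label{prop:simple}
There is a simple module of the given local type, finitely generated over $\C[x^{\pm1}]$, if and only if there is a stable flagged module of class $\beta$.
\end{prop}

\begin{proof}
Applying $\lambda$ to (\ref{eq:Fuchs}) shows that every flagged module has degree $0$. The algebra $A$ has no nonzero finite-dimensional modules, so every $A$-module finitely generated over $\C[x^{\pm1}]$ is free, and all its submodules are saturated. By Lemma \ref{lem:stable}, a flagged module is thus stable exactly when it is simple and its flags are minimal.

In a flagged module the eigenvalues of $u$ on $G_0/tG_0$ are among the representatives, so $u$ acts on this space by $T_v$. Different blocks of weights carry different eigenvalues. For minimal flags, $\gamma_j$ with $j=(\xi_j,k)$ is therefore the number of Jordan blocks of eigenvalue $\xi_j$ and size at least $k$. Conversely, a simple module of the given type has lattices $G_0$ as in Section \ref{sec:torus}, and $G_j=(u-\xi_j)\cdots(u-\xi_1)G_0+tG_0$ defines minimal flags of class $\beta$.
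\end{proof}

\begin{prop}\label{prop:reduction}
Let $R\subset\C$ be a finitely generated ring containing $\Gamma$, and keep the weights $\alpha_j$ fixed. For all closed points in a dense open subset of $\mathrm{Spec}\,R$, a stable flagged module of class $\beta$ exists over $\C$ if and only if one exists over the algebraic closure of the residue field.
\end{prop}

\begin{proof}
By Chevalley's theorem, it suffices to express existence by finitely many polynomial conditions and quantifiers, uniformly in the field.

First we bound $\E=\bigoplus\O(a_i)$, where $a_1\geq\dots\geq a_n$. Its Euler characteristic is $-\alpha\cdot\beta$. The poles of $y$ at $0$ and $\infty$ have order at most a constant $c$ depending on the rays. Let $i$ be the first index with $a_i-a_{i+1}>2c$, or $i=n$ if there is none. The first $i$ summands form a $y$-stable subbundle, which has $\chi\leq0$ by stability. Hence $a_1\leq2cn$. There are thus finitely many splitting types, and the entries of the matrix of $y$ are Laurent polynomials of bounded degree.

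Next we show that the formal decompositions impose conditions on finite jets only. Work at $0$. Let $y_0$ be block diagonal on $L=\bigoplus_vG_0$ and satisfy the flag conditions, and let $\theta$ be conjugation by $y_0$. On each off-diagonal block of $\End(L)[x^{-1}]$, the powers of either $\theta$ or $\theta^{-1}$ tend to $0$, at a rate depending only on the rays. So $\theta-1$ is invertible there, and its inverse loses a bounded power of $x$.

Suppose $y=(1+Y)y_0$ with $Y\in x^m\End L$. Let $Y'$ be off-diagonal with $(\theta-1)Y'$ equal to the off-diagonal part of $Y$. Conjugation by $1+Y'$ makes $y$ block diagonal up to order $2m-c'$, for a constant $c'$. If $m$ exceeds a bound depending only on the rays, iteration gives an exact decomposition, and changes $y_0$ only to high order. The flags lie between $xL$ and $L$, so the flag conditions persist. A flagged structure can therefore be specified by a jet of bounded order of an adapted frame, together with subspaces of the fibres of $\E$ at $0$ and $\infty$.

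Finally we apply Lemma \ref{lem:stable}. Minimality is a condition of linear algebra on these fibres. A saturated submodule of nonnegative degree gives a subbundle of $\E$ with $\chi$ bounded below, so it lies in a bounded family. Its class is determined by the intersections of its fibres at $0$ and $\infty$ with the given subspaces. Only finitely many classes and Euler characteristics occur.
\end{proof}

\section{Stable sheaves of dimension $1$ on rational surfaces}\label{sec:sheaves}

Let $k$ be algebraically closed of characteristic different from $2$ and $3$. Take $Z$ over $k$, with torus coordinates $\sx,\sy$. Then $\su_v=-\sx^{-d}\sy^r$ is a coordinate on $Z_v$. Given $\Xi_j\in k^*$ and an ordering of each $J_v$, blow up in turn the points $\su_v=\Xi_j$ on the strict transform of $Z_v$. This gives $\rho:X\to Z$ with $\Pic X=\Pi$. The strict transforms $D_v$ form an anticanonical cycle $D$, so $S=X\setminus D$ is symplectic. We have $h^0(\O_D)=1$.

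For $\gamma\in\Lambda$, the line bundle $\O(\gamma)|_{D_v}$ is trivialised by $\prod_{j\in J_v}(\Xi_j-\su_v)^{\gamma_j}$. The leading coefficients of this function at the two ends of $D_v$, as a function of the character $-\su_v$, have ratio $\prod_{j\in J_v}\Xi_j^{\gamma_j}$. Going round the cycle, we find
$$
\Lambda_0:=\{\gamma\in\Lambda:\O(\gamma)|_D\cong\O_D\}=\{\gamma\in\Lambda:\Xi^\gamma=1\}.
$$
Call a class \emph{$S$-effective} if it is represented by an effective divisor of $X$ contained in $S$. Such classes lie in $\Lambda_0$. Let $\N$ be the set of $(-2)$-curves in $S$. By adjunction, an irreducible curve of negative square is a component of $D$, a $(-1)$-curve, or an element of $\N$. Fix an ample class $H$.

We use Harbourne's theorem \cite[Theorem III.1]{Har}, together with the Bertini lemma in Section II of that paper. \emph{A nonzero nef class $\gamma\in\Lambda_0$ is $S$-effective, and one of the following holds.}
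\begin{itemize}
\item[(a)] $\gamma^2>0$, the general member of $|\gamma|$ is integral, and $\dim|\gamma|=g(\gamma)$.
\item[(b)] $\gamma=m\Phi$, where $|\Phi|$ is a base point free pencil of curves of genus $1$, and every member of $|\gamma|$ is a sum of $m$ fibres.
\item[(c)] $\gamma=m\Phi+C$ with $\Phi$ as in (b), $m\geq2$, $C\in\N$ and $C\cdot\Phi=1$. The curve $C$ is fixed, and $\dim|\gamma|=m=g(\gamma)$.
\end{itemize}
By the assumption on the characteristic, the general member of $|\Phi|$ is smooth.

We also use three classical facts on $W$.
\begin{itemize}
\item If $\eta,\eta'$ pair nonnegatively with the simple roots, then $\eta\cdot w\eta'\geq\eta\cdot\eta'$ for all $w\in W$ \cite[Ch.~3]{Kac}. This applies to standard classes and to $\epsilon_N$. Imaginary roots have nonnegative square.
\item Every $(-1)$-curve lies in $W\epsilon_N$ \cite{Nag}. (Special points are reduced to general ones by deforming the curve.)
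\item An element of $W$ acting as a reflection is conjugate to a simple reflection. This follows from the classification of involutions in \cite{Ric}.
\end{itemize}

\begin{lem}\label{lem:roots}
Let $\Delta$ be the set of roots $\gamma\in\Lambda_0$ with $H\cdot\gamma>0$.
\begin{enumerate}
\item $\Delta$ contains $\N$ and the nonzero nef classes of $\Lambda_0$.
\item For every root $\gamma\in\Lambda_0$, one of $\pm\gamma$ is $S$-effective. For $C\in\N$, the reflection $s_C$ permutes $\Delta\setminus\{C\}$.
\item If $\gamma\neq0$ is $S$-effective, then $\dim|\gamma|\geq g(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We argue as in \cite{Fri}. If $E^2=E\cdot K=-1$, then $E$ or $K-E$ is effective by Riemann--Roch. So for any nef $L$ with $L\cdot K<0$, the class $E$ is effective if and only if $L\cdot E\geq0$. With $L=h$, this shows that the elements of $W\epsilon_N$ are effective.

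A class in the closed positive cone that is nonnegative on $W\epsilon_N$ has a standard translate: minimise its product with $h$ over $W$, and sort the multiplicities. This proves the claim on nef classes.

For $C\in\N$, the class $L=H+s_CH$ is nef and fixed by $s_C$. Hence $s_C$ preserves the effectivity of the classes $E$ above. So $s_Ch$ is nonnegative on $W\epsilon_N$, and some $ws_Ch$ is standard. By Noether's inequality, the only standard class of square $1$ and product $-3$ with $K$ is $h$. Thus $ws_C$ fixes $h$ and $K$, and so it permutes the $\epsilon_i$. Therefore $s_C\in W$, and $C$ is a real root.

(2) Let $W_S\subset W$ be generated by the $s_C$ with $C\in\N$. It fixes the $D_v$ and preserves $\Lambda_0$. Suppose $L$ lies in the closed positive cone and is nonnegative on the $D_v$ and on $W\epsilon_N$. Reflect $L$ in curves of $\N$ that it meets negatively. Each step lowers $H\cdot L$, so the process ends with a nef class. If $L$ is an imaginary root in $\Delta$, it follows that $L$ is a nef class of $\Lambda_0$ plus curves of $\N$. So it is $S$-effective, and $s_CL\in\Delta$.

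Let $\gamma\in\Lambda_0$ be a real root. The class $L=H+s_\gamma H$ satisfies the hypotheses above, and $L^2>0$, $L\cdot\gamma=0$, $L\cdot K<0$. Translating $\gamma$ and $L$ by $W_S$, assume that $L$ is nef. Then neither of $K\pm\gamma$ is effective. If $-\gamma$ is effective, its section is nonzero on $D$, hence nowhere zero on $D$. Otherwise $h^2(K+\gamma)=0$, and $\chi(K+\gamma)=0$ gives $h^1(K+\gamma)=0$. Then the trivialising section of $\O(\gamma)|_D$ lifts to $X$.

In both cases one of $\pm\gamma$ is a sum of curves in $S$ orthogonal to $L$. These form an ADE configuration, so $\gamma\in W_S\N$. Distinct curves of $\N$ meet nonnegatively. By the theory of Coxeter groups, each element of $W_S\N$ is a combination of such curves with coefficients of one sign, and $s_C$ permutes the positive ones other than $C$.

(3) Restriction to $D$ gives $h^0(\gamma)=h^0(K+\gamma)+1$. Since $h^2(K+\gamma)=0$, we have $h^0(K+\gamma)\geq\chi(K+\gamma)=g(\gamma)$.
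\end{proof}

Let $\mathcal C$ be the category of coherent sheaves on $X$ supported in $S$. The class $[F]$ of such a sheaf is its first Chern class. For $B\in\Pi\otimes\R$ put
$$
\deg_BF=\chi(F)+B\cdot[F],
$$
and call the stable objects \emph{$B$-stable}. They are pure of dimension $1$ and have only scalar endomorphisms. For $F,F'\in\mathcal C$ we have $\Ext^i(F,F')^*=\Ext^{2-i}(F',F)$ and $\chi(F,F')=-[F]\cdot[F']$.

Put $\Delta_B=\{\gamma\in\Delta:B\cdot\gamma\in\Z\}$, and define $\Sigma_B\subset\Delta_B$ by the same inequalities as $\Sigma_\xi$.

\begin{prop}\label{prop:sheaves}
There is a $B$-stable sheaf of class $\beta$ if and only if $\beta\in\Sigma_B$.
\end{prop}

The proof needs three lemmas.

\begin{lem}\label{lem:transfer}
Let $\Psi$ be an equivalence of triangulated categories with hearts $\mathcal A$ and $\mathcal A'$, compatible with additive degree functions. Suppose that for every $G\in\mathcal A$ the cohomology of $\Psi G$ lies in degrees $-1,0,1$, that $H^{-1}$ is zero or has negative degree, and that $H^1$ is zero or has positive degree. If $F\in\mathcal A$ and $\Psi F$ is a stable object of $\mathcal A'$, then $F$ is stable.
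\end{lem}

\begin{proof}
An exact sequence $0\to G\to F\to Q\to0$ gives $H^{-1}\Psi G=0$ and an exact sequence
$$
0\to H^{-1}\Psi Q\to H^0\Psi G\to\Psi F .
$$
Let $I$ be the image of the last map. Then
$$
\deg G=\deg H^{-1}\Psi Q+\deg I-\deg H^1\Psi G\leq0 .
$$
Equality forces $\Psi G=I$, with $I=0$ or $I=\Psi F$.
\end{proof}

\begin{lem}\label{lem:reflection}
Let $C\in\N$ and $B\cdot C\notin\Z$. There is a $B$-stable sheaf of class $\beta$ if and only if there is an $s_CB$-stable sheaf of class $s_C\beta$.
\end{lem}

\begin{proof}
By symmetry one implication suffices. Choose $T=\O_C(i)$ with $0<\deg_BT<1$, and let $\Tw$ be the spherical twist by $T$ \cite{ST}. Let $F$ be $B$-stable. There is a triangle
$$
\Tw^{-1}F\to F\to R\Hom(F,T)^*\otimes T .
$$
By stability $\Ext^2(F,T)=\Hom(T,F)^*=0$. The image of $F\to\Hom(F,T)^*\otimes T$ is a sum of sheaves $\O_C(i')$ with $i'\leq i$. Each is a quotient of $F$, so $i'=i$. The image is then a direct summand, and hence the map is onto. Thus $F'=\Tw^{-1}F$ is a sheaf, of class $s_C\beta$.

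For $G\in\mathcal C$ we have $H^1\Tw G=\Ext^2(T,G)\otimes T$. The sheaf $H^{-1}\Tw G$ is the kernel of $\Hom(T,G)\otimes T\to G$. It receives no nonzero map from $T$, so it is a sum of sheaves $\O_C(i')$ with $i'<i$. By Lemma \ref{lem:transfer}, $F'$ is stable for $\deg_B\circ\Tw$. This is the degree function of $s_CB+(i+1)C$. So $F'\otimes\O((i+1)C)$ is $s_CB$-stable.
\end{proof}

\begin{lem}\label{lem:Mukai}
If there is a $B$-stable sheaf of class $\beta$, then the supports of such sheaves fill a subset of $|\beta|$ of dimension at least $g(\beta)$.
\end{lem}

\begin{proof}
Write $g=g(\beta)$. Stability is an open condition by Grothendieck's boundedness lemma \cite[\S\S1.7, 2.3]{HL}. So the stable sheaves form an open subspace $\mathcal M$ of the algebraic space of simple sheaves \cite{AK}. At $F\in\mathcal M$ we have $\dim\Ext^1(F,F)=2g$ and $\dim\Ext^2(F,F)=1$.

Deform $X$ over a curve by moving one $\Xi_j$ with $\beta_j\neq0$. By obstruction theory, the relative moduli space has dimension at least $1+2g-1$ at $F$. Near $F$ it lies over the finite set where $\Xi^\beta=1$. Hence $\dim_F\mathcal M\geq2g$. It remains to show that the sheaves supported on a fixed complete curve $Y\subset S$ form a family of dimension at most $g$.

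The Mukai pairing \cite{Muk} on $\Ext^1(F,F)$ is the Yoneda product followed by the trace
$$
\Ext^2(F,F)\cong\Ext^2(F,F\otimes K)\to H^2(X,K).
$$
It is nondegenerate by Serre duality. Let $k'$ be the function field of a variety over $k$, and let $\mathcal F$ be a coherent sheaf on $X_{k'}$ supported on $Y_{k'}$. Pulling the pairing back by the Kodaira--Spencer map $\Der_k(k')\to\Ext^1(\mathcal F,\mathcal F)$ gives a bilinear form $\sigma_{\mathcal F}$.

This form is additive in short exact sequences. Indeed, the Kodaira--Spencer classes lift to the filtered $\Ext$ group, on which the trace is additive \cite[V.3.7]{Ill}. The Grothendieck group of sheaves supported on $Y_{k'}$ is generated by the structure sheaves of the components and of the closed points. For a component, or for a point defined over $k$, the Kodaira--Spencer map is zero. Any other closed point lies in the smooth locus of a component. Its Kodaira--Spencer classes come from $\Ext^1$ on that smooth curve, where $\Ext^2$ vanishes. So $\sigma_{\mathcal F}=0$ for all $\mathcal F$.

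Apply this at the generic point of a component of a fibre of the support map, in an \'etale chart of $\mathcal M$. The Kodaira--Spencer map is then injective, and its image is isotropic in a space of dimension $2g$. So the fibre has dimension at most $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheaves}]
Both conditions fail unless $\beta$ is nonzero and $S$-effective with $B\cdot\beta\in\Z$. Assume this, and use induction on $H\cdot\beta$, for all $B$ at once.

Suppose that $\beta\cdot C<0$ for some $C\in\N$. If $B\cdot C\notin\Z$, then $s_C$ maps $\Delta_B$ onto $\Delta_{s_CB}$ by Lemma \ref{lem:roots}, and so it maps $\Sigma_B$ onto $\Sigma_{s_CB}$. Since $H\cdot s_C\beta<H\cdot\beta$, we conclude by Lemma \ref{lem:reflection}.

If $B\cdot C\in\Z$, then some $T=\O_C(i)$ is stable, and both conditions hold for $\beta=C$. Let $\beta\neq C$. A stable $F$ of class $\beta$ would have $\chi(T,F)>0$. There would be a nonzero map $T\to F$ or $F\to T$, and it would be an isomorphism, which is absurd. If $\beta\in\Delta_B$, the decomposition $\beta=s_C\beta+C+\dots+C$ shows that $\beta\notin\Sigma_B$. So both conditions fail.

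We may now assume that $\beta$ is nef, so that $\beta\in\Delta_B$. In cases (a) and (c) we use the following remark. Suppose $\beta=\sum\gamma^{(i)}$ violates the inequality defining $\Sigma_B$. The addition map $\prod|\gamma^{(i)}|\to|\beta|$ is finite, and $\dim|\beta|=g(\beta)$. By Lemma \ref{lem:roots}(3) the map is onto, and $\dim|\gamma^{(i)}|=g(\gamma^{(i)})$ for all $i$.

\emph{Case (a).} There is an integral member, so $\beta\in\Sigma_B$ by the remark. A line bundle on an integral member in $S$ with $\chi=-B\cdot\beta$ is stable.

\emph{Case (b).} Let $m_0$ be the order of $B\cdot\Phi$ in $\R/\Z$. It divides $m$. If $m=m_0$, a smooth fibre carries a stable bundle of rank $m$ and degree $-mB\cdot\Phi$, since these numbers are coprime \cite{Ati}, \cite{Oda}. An imaginary summand of $\beta$ is orthogonal to $\Phi$, hence proportional to $\Phi$, hence an integral multiple of $\Phi$ by Harbourne's theorem. So a nontrivial decomposition in $\Delta_B$ involves only real roots, and $\beta\in\Sigma_B$.

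If $m>m_0$, the decomposition into copies of $m_0\Phi$ shows that $\beta\notin\Sigma_B$. A stable sheaf has connected support, so it lies over one point of the base of the pencil. By Lemma \ref{lem:Mukai} this point moves, so we may assume that the fibre is smooth. A local parameter on the base acts as a nilpotent endomorphism, hence as zero. We obtain a stable bundle on an elliptic curve whose rank and degree are not coprime. This is impossible by the same references.

\emph{Case (c).} The general member is $Y=C+\Phi_1+\dots+\Phi_m$, where the $\Phi_i$ are distinct smooth fibres, each meeting $C$ transversally at one point.

Suppose $B\cdot\Phi\notin\Z$. Choose a line bundle on $Y$ with $\deg_B=0$ whose restriction to each $\Phi_i$ has $\deg_B\in(0,1)$. A proper subcurve is either a union of fibres or the complement of such a union. In the first case the restriction to it has positive degree. In the second the kernel of the restriction has negative degree. So the line bundle is stable. A violating decomposition would, by the remark, split $Y$ into subcurves. One of them omits $C$, so its class is $m'\Phi$, and $m'=\dim|m'\Phi|=g(m'\Phi)=1$. But $\Phi\notin\Delta_B$. Hence $\beta\in\Sigma_B$.

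Suppose $B\cdot\Phi\in\Z$. The decomposition $\beta=C+\Phi+\dots+\Phi$ shows that $\beta\notin\Sigma_B$. If a stable sheaf existed, Lemma \ref{lem:Mukai} would give a stable $F$ with support $Y$. Let $Q$ be $F|_{\Phi_1}$ modulo torsion, and let $Q'\subset F$ be the subsheaf of sections supported on $\Phi_1$. Then $Q'$ embeds in the line bundle $Q$. The cokernel is killed by the equation of $C$, so it has length at most $1$. This contradicts $\deg_BQ'<0<\deg_BQ$, since both degrees are integers.
\end{proof}

\section{The spectral correspondence at roots of unity}\label{sec:spectral}

In view of Proposition \ref{prop:dictionary}, Theorem \ref{thm:main} follows from the next statement.

\begin{thm}\label{thm:precise}
Let $q\in\C^*$ not be a root of unity. A nonzero local type belongs to a simple $A$-module if and only if $\beta\in\Lambda$ and $\beta\in\Sigma_\xi$.
\end{thm}

\begin{proof}
A Fourier transform only changes the coordinates on the torus of $Z$, so it does not affect the criterion. We may therefore assume $r\neq0$ for all the prescribed rays. If a simple quotient $M$ of $A/AP$ is given, we may also assume that the extreme coefficients of $P$, as a Laurent polynomial in $y$, are units of $\C[x^{\pm1}]$. Then $M$ is finitely generated over $\C[x^{\pm1}]$. By Proposition \ref{prop:simple} we must decide whether there is a stable flagged module of class $\beta$. By Lemma \ref{lem:Fuchs} we may assume $\beta\in\Lambda$.

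Take $R$ as in Proposition \ref{prop:reduction}, and invert in it $6$ and the elements $1-\zeta$ for the torsion elements $\zeta\neq1$ of $\Gamma$. Choose a closed point as in that proposition. We now work over the algebraic closure $k$ of its finite residue field. Let $\ell$ be the order of $q$ in $k^*$.

Put $\sx=-(-x)^\ell$ and $\sy=-(-y)^\ell$. Then $A$ is an Azumaya algebra of degree $\ell$ over its centre $k[\sx^{\pm1},\sy^{\pm1}]$. We have $(x^ay^b)^\ell=(-1)^{ab(\ell-1)}x^{a\ell}y^{b\ell}$, and $a+b+ab$ is odd for primitive $(a,b)$. It follows that $u_v^\ell=\su_v$. Put $\st_v=t_v^\ell$ and $\Xi_j=\xi_j^\ell$.

For each $v$ and each value $c$ among the $\Xi_j$, $j\in J_v$, fix an $\ell$-th root $c_0$ of $c$. For $\Xi_j=c$ define
$$
q^{i_j}\xi_j=c_0,\quad 0\leq i_j<\ell,\qquad \alpha'_j=(i_j+\alpha_j)/\ell .
$$
Reorder $J_v$ by increasing $\alpha'_j$, keeping the old order among equal values. Let $X$ be the surface of Section \ref{sec:sheaves} for the $\Xi_j$ in this order. By a \emph{commutative flagged module} we mean a flagged module over $k[\sx^{\pm1},\sy^{\pm1}]$ for the data $(1,\Xi,\alpha')$.

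For $\gamma\in\Lambda_0$ there is a unique $\nu\in\Z/\ell$ with $q^\nu\xi^\gamma=1$ in $k$. Choose $B\in\Pi\otimes\R$ with
\begin{equation}\label{eq:B}
B\cdot\gamma\equiv(\nu+\alpha\cdot\gamma)/\ell\pmod\Z\qquad(\gamma\in\Lambda_0).
\end{equation}
This is possible because the right hand side is a homomorphism to the divisible group $\R/\Z$.

We claim that $\Delta_B=\Delta_\xi$. The conditions $\gamma\in\Lambda_0$ and $B\cdot\gamma\in\Z$ hold exactly when, for some integer $\nu$, the element $q^\nu\xi^\gamma\in\Gamma$ reduces to $1$ and lies in $\ker\lambda$. Reduction is injective on $\ker\lambda$, so this means that $\xi^\gamma\in q^{\Z}$ over $\C$.

It remains to compare the two notions of positivity. An $S$-effective class has $\sum\gamma_j>0$ unless it is contracted by $\rho$. A contracted $S$-effective root is $e_j-e_{j'}$, where $j$ precedes $j'$ in some $J_v$. If it lies in $\Delta_B$, then $\xi_j=\xi_{j'}$ over $\C$, and the old and new orders of $j,j'$ agree. So every element of $\Delta_B$ is positive. By Lemma \ref{lem:roots}(2), and since $\gamma$ and $-\gamma$ are never both positive, the claim follows. Thus $\Sigma_B=\Sigma_\xi$. By Proposition \ref{prop:sheaves}, the theorem is reduced to the following.

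\begin{prop}\label{prop:spectral}
Over $k$, there is a stable flagged module of class $\beta$ if and only if there is a $B$-stable sheaf of class $\beta$.
\end{prop}

We pass first from flagged modules to commutative ones, and then to sheaves. Given real numbers $\delta_C$ indexed by the irreducible curves in the torus, put
$$
\deg_\delta M'=\deg M'+\sum_C\delta_C\mult_CM'
$$
for a commutative flagged module $M'$. Here $\mult_C$ is the length at the generic point of $C$.

\begin{lem}\label{lem:Morita}
Let $P\in k[\sx^{\pm1},\sy^{\pm1}]$ define a curve which is finite over $k[\sx^{\pm1}]$. There is an equivalence $M\mapsto M'$ from flagged modules killed by $P$ to commutative flagged modules killed by $P$. It preserves classes and flagged submodules, and $\deg M=\ell\deg_\delta M'$ for suitable numbers $\delta_C$.
\end{lem}

\begin{proof}[Proof of the Lemma]
Let $O=k[\sx^{\pm1},\sy^{\pm1}]/(P)$. The Brauer group of a curve over $k$ vanishes, whether or not the curve is reduced. So $A/(P)=\End_O(Q)$ with $Q$ projective of rank $\ell$, and $M=Q\otimes_OM'$ defines an equivalence on the underlying modules.

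The Artinian rings $O\otimes k((\sx))$ and $O\otimes k((\sx^{-1}))$ decompose according to the boundary points of $Z$ through which the branches of the curve pass. Let $O_{v,c}$ be the factor of the point $\su_v=c$ of $Z_v$. The modules $M_v$ and their flags decompose accordingly, and only the values $c=\Xi_j$ contribute.

On the summand $M_{v,c}$ the equation $u^\ell=\su$ gives idempotents $\pi_i$, $i\in\Z/\ell$, such that $u-q^ic_0$ is topologically nilpotent on $\pi_iM_{v,c}$. The operator $t$ maps $\pi_iM_{v,c}$ isomorphically onto $\pi_{i+1}M_{v,c}$. So $\pi_0(Q\otimes O_{v,c})$ has rank $1$ over the Artinian ring $O_{v,c}$, and it is free. Fixing a generator identifies $\pi_0M_{v,c}$ with $M'_{v,c}$, functorially in $M$.

A flag in $M_{v,c}$ is determined by the chain of lattices $\pi_0t^iG_j$, because $\pi_{-i}G_j=t^{-i}\pi_0t^iG_j$. This chain is periodic under $\st$. On $t^iG_{j-1}/t^iG_j$ the operator $u$ acts by $q^i\xi_j$. So for $0\leq i<\ell$ the chain jumps only when $\Xi_j=c$ and $i=i_j$, and the jump has dimension $\gamma_j$. On $\pi_0M_{v,c}$ the operator $u$ is a power series in $\su-c$, and $u-c_0$ is a unit times $\su-c$. The chain is therefore exactly a commutative flag in the new order, and every commutative flag arises in this way. The real filtrations are related by $G'^{\,a/\ell}=\pi_0G^a$.

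Let $\tilde M\subset M$ be a flagged submodule of full rank. Then $\dim M/\tilde M=\ell\dim M'/\tilde M'$. At each boundary point,
$$
\int_0^1\dim G^a/\tilde G^a\,da=\int_0^\ell\dim\pi_0(G^a/\tilde G^a)\,da=\ell\int_0^1\dim G'^{\,a}/\tilde G'^{\,a}\,da .
$$
By (\ref{eq:colength}), the difference $\ell^{-1}\deg M-\deg M'$ takes the same value on $M$ and $\tilde M$. Two flagged modules with the same generic fibre have a common flagged submodule of full rank, namely their intersection. So this difference depends only on the generic fibre. It is additive, hence a linear function of the multiplicities $\mult_CM'$.
\end{proof}

For $F\in\mathcal C$ put
$$
\deg_\delta F=\chi(F)+\alpha'\cdot[F]+\sum_C\delta_C\mult_CF,
$$
where $\alpha'\cdot\gamma=\sum\alpha'_j\gamma_j$ as before. For $j\in J_v$, numbered in the new order, let $E_j=e_1+\dots+e_j$, and let $E_0=0$.

\begin{lem}\label{lem:tilting}
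For any $\delta$, the assignment $F\mapsto(\rho_*F(-E_j))_j$ is a bijection from the $\deg_\delta$-stable sheaves not contracted by $\rho$ to the $\deg_\delta$-stable commutative flagged modules. It preserves the class and the restriction to the torus.
\end{lem}

\begin{proof}[Proof of the Lemma]
We use a relative tilting bundle, as in \cite{VdB}. Let $\mathcal T$ be the sum of $\O$ and all the $\O(E_j)$. Work near $Z_v$. For $i\geq j$ we have $R\rho_*\O(E_i-E_j)=\O_Z$. For $i<j$, pushing down to the $i$-th blow-up gives the ideal of a finite subscheme of the strict transform of $Z_v$. That curve maps isomorphically to $Z_v$, so
$$
R\rho_*\O(E_i-E_j)=\Big(\st,\ \prod_{i<l\leq j}(\su-\Xi_l)\Big)\subset\O_Z .
$$
A complex $F$ with $R\rho_*F(-E_j)=0$ for all $j$ is zero, by induction on the number of blow-ups. Indeed, the induction hypothesis shows that $F$ is a sum of shifts of $\O_{e_w}(-1)$, and the condition for $j=w$ excludes these. So
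$$
\Psi F=(R\rho_*F(-E_j))_j
$$
is an equivalence from $D^b(X)$ to the derived category of coherent modules over $\rho_*\mathcal{E}nd\,\mathcal T$.

Near $Z_v$ we have $\O(-E_w-D_v)=\st\O$, and $D_v$ is finite over $Z$. So the support of $F$ misses $D_v$ exactly when $\st:R\rho_*F\to R\rho_*F(-E_w)$ is an isomorphism along $Z_v$. This includes the rays with $w=0$. Let $\mathcal P$ be the category of modules $(G_j)$ satisfying this condition for every ray.

Consider an object of $\mathcal P$ with no submodule of finite length. The $G_j$ are then lattices in their common restriction to the torus, and the ideals above impose precisely the flag conditions. The support is finite over $k[\sx^{\pm1}]$ on the torus, because no prescribed ray has $r=0$. By formal gluing at the boundary points, these objects are the commutative flagged modules. Classes and degrees agree, since $\chi(F)=\chi(\E)$ and $\dim G_{j-1}/G_j=[F]\cdot e_j$.

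The fibres of $\rho$ have dimension at most $1$, so $\mathcal P$ is a tilt of $\mathcal C$. Explicitly, let $\mathcal F\subset\mathcal C$ consist of the sheaves with $\rho_*F(-E_j)=0$ for all $j$. For $G\in\mathcal P$, the complex $\Psi^{-1}G$ lies in degrees $-1,0$. Its $H^{-1}$ belongs to $\mathcal F$, and $\Psi H^{-1}[1]$ is a subobject of $G$. For $F\in\mathcal C$, the complex $\Psi F$ lies in degrees $0,1$, and $H^1\Psi F=\Psi F''[1]$ for a quotient $F''\in\mathcal F$ of $F$.

A complex $F$ supported in $S$ over finitely many points of $Z_v$ has
\begin{equation}\label{eq:vertical}
\deg_\delta F=(1+\alpha'_1-\alpha'_w)\chi(F)+\sum_{0<j<w}(\alpha'_{j+1}-\alpha'_j)\chi(F(-E_j)).
\end{equation}
So objects of finite length in $\mathcal P$ have nonnegative degree. Now let $0\neq F\in\mathcal F$. It is supported on contracted curves, and we may assume that these lie over one $Z_v$. The divisors $-E_j$ are nonnegative on such curves, so $\chi(F)\leq\chi(F(-E_j))\leq0$. These numbers do not all vanish, as $\Psi F\neq0$. Hence $\chi(F)<0$, and $\deg_\delta F<0$ by (\ref{eq:vertical}).

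It follows that a stable sheaf has no nonzero quotient in $\mathcal F$, so $\Psi$ maps it into $\mathcal P$. Likewise $\Psi^{-1}$ maps a stable object of $\mathcal P$ into $\mathcal C$. Lemma \ref{lem:transfer} applies to both $\Psi$ and $\Psi^{-1}$, so the stable objects correspond. Finally, a stable object of $\mathcal P$ of positive rank has no subobject of finite length. It is therefore a commutative flagged module, and its subobjects are its flagged submodules.
\end{proof}

We can now prove Proposition \ref{prop:spectral}. Suppose we are given a stable flagged module or a $B$-stable sheaf, of class $\beta$. Choose $P$ as in Lemma \ref{lem:Morita} killing the module, or the restriction of the sheaf to the torus, and take the resulting $\delta_C$. Put $\delta_C=0$ for curves contracted by $\rho$. We claim that
\begin{equation}\label{eq:congruence}
\alpha'\cdot C+\delta_C\equiv B\cdot C\pmod\Z
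\end{equation}
for every complete irreducible curve $C\subset S$ which is contracted or lies over $P=0$.

A contracted curve has class $\gamma=e_j-e_{j'}$ with $\Xi_j=\Xi_{j'}$. Here $\gamma_j=-1$, $\gamma_{j'}=1$, and $\nu=i_{j'}-i_j$ in (\ref{eq:B}). Both sides of (\ref{eq:congruence}) are then congruent to $\alpha'_{j'}-\alpha'_j$.

For any other $C$, the object $\Psi\O_C$ is a commutative flagged module of class $C$ and multiplicity $1$. Let $M$ correspond to it under Lemma \ref{lem:Morita}. Then $\ell^{-1}\deg M$ is congruent to the left hand side of (\ref{eq:congruence}). By (\ref{eq:Fuchs}) and (\ref{eq:B}) it is also congruent to the right hand side. This proves the claim.

A projective curve, reduced or not, carries line bundles with arbitrary degrees on its components. By (\ref{eq:congruence}), tensoring with such a line bundle on the support turns a $\deg_\delta$-stable sheaf lying over $P=0$ into a $B$-stable sheaf, and conversely. This changes neither the class nor the annihilator. Since $\sum\beta_j>0$, a sheaf of class $\beta$ is not contracted by $\rho$. Lemmas \ref{lem:Morita} and \ref{lem:tilting} now give Proposition \ref{prop:spectral}, and with it the theorem.
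\end{proof}

\begin{rem}
The criterion depends on the eigenvalues only through the subgroup $\{\gamma\in\Lambda:\xi^\gamma\in q^{\Z}\}$. If this subgroup is $\Z\beta$, a solution exists exactly when $\beta$ is a root. In general only finitely many decompositions have to be tested, since their terms are effective classes of bounded degree on $X$.
\end{rem}

\begin{rem}
Take rank $2m$ and regular singularities at $0$ and $\infty$, each semisimple with two eigenvalues of multiplicity $m$. Take two orbits with $m$ elementary divisors equal to $1$, and two further orbits with $m$ elementary divisors equal to $-1$, all other elementary divisors being $0$. For $m=1$ these are the local data of the $q$-Painlev\'e VI equation. Here $\beta=m\beta_0$ with $\beta_0=(1,\dots,1)\in\Z^8$. The lattice $\Lambda$ is negative semidefinite, and its imaginary roots are the nonzero multiples of $\beta_0$. By Theorem \ref{thm:precise}, an irreducible equation exists if and only if $\xi^{\beta_0}$ has order exactly $m$ in $\C^*/q^{\Z}$.
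\end{rem}

\end{document}
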